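\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Per}{\operatorname{Per}_s}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Tangent cones of nonlocal minimal surfaces]{Uniqueness of regular tangent cones for nonlocal minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

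\begin{abstract}
We consider nonlocal minimal surfaces of any order $s\in(0,1)$ in $\R^n$, $n\ge3$, and ask whether their blow-up and blow-down limits depend on the sequence of scales. We prove that they do not, as soon as one limit cone is smooth away from its vertex. The section of the surface by the sphere of radius $r$ is then, after rescaling, the graph of a function $\varphi_r$ over the link of the cone, and
\[
\|\varphi_r\|_{C^k}\le C_k|\log r|^{-\gamma},\quad\text{as }r\to0\text{, respectively }r\to\infty,
\]
for all $k$ and some $\gamma>0$. This is the nonlocal counterpart of L.~Simon's uniqueness theorem. No integrability, stability or symmetry of the cone is assumed. The result covers minimizers and, more generally, stationary viscosity solutions. In the lowest dimension in which singular minimizing cones can occur, it follows that all tangent cones of minimizers are unique and that only finitely many densities are possible.
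\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the behavior, at very small and at very large scales, of sets $E\subset\R^n$, $n\ge3$, whose boundary satisfies
\begin{equation}\label{eq}
H_E(x):=\mathrm{p.v.}\int_{\R^n}\frac{\chi_{E^c}(z)-\chi_E(z)}{|x-z|^{n+s}}\,dz=0,\qquad x\in\partial E\cap\Omega .
\end{equation}
Here $s\in(0,1)$ and $\Omega$ is open. Equation \eqref{eq} is the Euler--Lagrange equation of the interaction energy
\[
\Per(E;\Omega)=\iint_{(E\times E^c)\setminus(\Omega^c\times\Omega^c)}\frac{dx\,dz}{|x-z|^{n+s}},
\]
whose minimizers were introduced by Caffarelli, Roquejoffre and Savin \cite{CRS}. Its solutions describe sharp interfaces in phase transition models with long-range interactions (see \cite{MSW}).

The regularity theory for \eqref{eq} rests on the study of cones. By the monotonicity formula of \cite{CRS}, the dilations $E/r$ of a minimizer converge to a cone along suitable sequences $r\to0$. The same holds as $r\to\infty$ if $\Omega=\R^n$. If a blow-up is a half-space, then $\partial E$ is smooth near the origin \cite{CRS,BFV}. Minimizing cones are flat in the plane \cite{SV}, and also for $n\le7$ when $s$ is close to $1$ \cite{CV}. On the other hand, D\'avila, del Pino and Wei \cite{DPW} found a family of Lawson-type cones which solve \eqref{eq} and have an isolated singularity, and they showed that these are stable in $\R^7$ for small $s$. Monotonicity and compactness were extended to stationary sets by Millot, Sire and Wang \cite{MSW}.

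These results leave open whether the limit cone is independent of the sequence of scales. A singular cone always belongs to a continuum of cones of the same density, if only because it can be rotated, and the monotonicity formula alone does not prevent $E/r$ from drifting along this continuum forever. For classical minimal surfaces and multiplicity one cones with smooth link, such a drift was excluded by Allard and Almgren \cite{AA} under an integrability condition, and by Simon \cite{S1} in general. A corresponding theorem for the one-phase free boundary problem is proved in \cite{ESV}. For \eqref{eq}, to the best of our knowledge, uniqueness has been established only when the limit is a half-space.

We prove the analogue of Simon's theorem for all $s\in(0,1)$ and $n\ge3$. If one blow-up, or one blow-down, of $E$ is a cone $\cC$ which is smooth away from its vertex, then $E/r\to\cC$ along the whole family of scales. Moreover, $\partial E/r$ meets the unit sphere in a graph $\varphi_r$ over the link of $\cC$, with
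\[
\|\varphi_r\|_{C^k}\le C_k|\log r|^{-\gamma},\qquad k\ge0
\]
(see Theorem \ref{main}). As a consequence, every tangent cone of every minimizer is unique when $n=3$ and $s$ is arbitrary, and when $n\le8$ and $s$ is close to $1$ (see Corollary \ref{cor}). We do not treat cones with a singular link, and we do not address the existence of singular \emph{minimizing} cones.

Our argument parallels the way in which Gal \cite[Section 5]{G} proves that solutions of a nonlocal aggregation equation converge to a single steady state. There, a \L ojasiewicz--Simon inequality for the nonlocal energy, taken from \cite{GG}, turns a square integrable dissipation into an integrable one. The dissipation controls the speed of the solution only in a negative Sobolev norm, and stronger norms are recovered by interpolation with uniform smoothing estimates. We too use such an inequality, and similar estimates, with $t=|\log r|$ as time and the monotonicity formula as energy identity. The use of \L ojasiewicz inequalities for tangent cones, and the reduction to an energy on spheres, are due to Simon \cite{S1,S2}. Interpolation with an arbitrarily small loss in the exponent is used for a similar purpose in \cite{CM}.

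Two features of \eqref{eq} have no counterpart in the local theory. First, the equation is nonlocal in $t$. It involves all past and future times, including those at which nothing is known about the regularity of $\partial E$. In Section \ref{diss} we show that the dissipation bounds the radial derivative of $\chi_E$ \emph{linearly} in the sense of distributions, with no regularity assumption. This suffices, because distant scales act through smooth kernels. Second, the monotone quantity is defined through an extension to $\R^{n+1}_+$ which is singular along $\partial E$, whereas the natural analytic functional is an interaction energy on the unit sphere of $\R^n$. In Section \ref{link} we prove that the two agree up to an error which is almost quadratic in the speed. The proof is completed in Section \ref{conv}.

\section{Stationary sets}\label{stat}

We first fix the notation. The letter $C$ stands for constants which may depend on $n$, $s$, the set $E$, the cone under consideration and a parameter $\epsilon\in(0,1)$, but never on $t$. Sets are identified up to null sets, and $\partial E$ consists of the points all of whose neighborhoods meet both $E$ and $E^c$ in positive measure. We write $S=\mathbb S^{n-1}$ and $X=(x,y)\in\R^n\times(0,\infty)$. The upper half-balls and the upper unit half-sphere in $\R^{n+1}$ are denoted by $B_r^+$ and $S_+$. Two cases are treated simultaneously:
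\begin{itemize}
\item[(i)] blow-up: $\Omega=B_2$, $0\in\partial E$ and $r(t)=e^{-t}$;
\item[(ii)] blow-down: $\Omega=\R^n$ and $r(t)=e^{t}$.
\end{itemize}
In both cases $E_t:=E/r(t)$, and we let $t\to\infty$. Our assumptions are as follows.

\begin{description}
\item[H1] $E$ is stationary. That is, for every bounded open $\Omega'\Subset\Omega$, the energy $\Per(E;\Omega')$ is finite and has zero derivative along the flow of any vector field in $C_c^\infty(\Omega')$.
\item[H2] Equation \eqref{eq} holds in the viscosity sense of \cite[Section 5]{CRS}.
\item[H3] In case (ii), $\Per(E;B_R)\le CR^{n-s}$ for all $R\ge1$.
\end{description}
Every local minimizer satisfies (H1)--(H3) \cite{CRS}. Every solution of \eqref{eq} with smooth boundary satisfies (H1) and (H2).

Let $u=\chi_E-\chi_{E^c}$, and let $U$ be its extension \cite{CS},
\[
U(\cdot,y)=P(\cdot,y)*u,\qquad P(X)=c_{n,s}\,y^s|X|^{-n-s}.
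\]
It solves $\dv(y^{1-s}\nabla U)=0$ for $y>0$. We denote by $u_t$ and $U_t$ the corresponding functions for $E_t$, and we set
\[
\Phi(r)=r^{s-n}\int_{B_r^+}y^{1-s}|\nabla U|^2\,dX .
\]
The next lemma collects the known facts which we use.

\begin{lemma}\label{known}
Assume (H1)--(H3).

(a) $\Phi$ is bounded on $(0,1]$ in case (i) and on $(0,\infty)$ in case (ii). For $r<R$ in this range,
\[
\Phi(R)-\Phi(r)=2\int_{B_R^+\setminus B_r^+}y^{1-s}\frac{(X\cdot\nabla U)^2}{|X|^{n+2-s}}\,dX .
\]

(b) Every sequence $t_j\to\infty$ has a subsequence along which $E_{t_j}$ converges in $L^1_{\rm loc}$ to a cone $\cC$. Any compact set disjoint from $\partial\cC$ is disjoint from $\partial E_{t_j}$ for large $j$.

(c) There is $\varepsilon_0=\varepsilon_0(n,s)>0$ with the following property. If a set $F$ satisfies (H2) in $B_1$ and
\[
B_1\cap\{x_n<-\varepsilon_0\}\subset F\cap B_1\subset\{x_n<\varepsilon_0\},
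\]
then $F$ coincides in $B_{1/4}$ with the subgraph of a smooth function, whose $C^k$ norm is bounded in terms of $n,s,k$. There $H_F=0$ holds pointwise.
\end{lemma}

For (a) and (b) see \cite[Section 6]{MSW}, and also \cite[Sections 4, 8 and 9]{CRS} for minimizers. Part (c) combines the improvement of flatness in \cite[Section 6]{CRS}, which uses only the viscosity equation (see also \cite{M}), with the estimates of \cite{BFV}.

\begin{definition}
The cones in Lemma \ref{known}(b) are the \emph{tangent cones} of $E$, at the origin in case (i) and at infinity in case (ii). A cone $\cC$ is \emph{regular} if $\Sigma=\partial\cC\cap S$ is a nonempty smooth embedded hypersurface of $S$, with $\cC$ lying on one side of it.
\end{definition}

We now pass to the variable $t$. Put $f(t,\omega)=u(r(t)\omega)$ for $t\in\R$ and $\omega\in S$. For $t\ge0$ put
\[
\Theta(t)=\Phi(r(t)),\qquad D(t)=\int_{S_+}y^{1-s}(X\cdot\nabla U_t)^2 .
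\]
We also set $\cE(V)=\int_{S_+}y^{1-s}|\nabla_{S_+}V|^2$. Differentiating the definition of $\Phi$ gives $r\Phi'=\cE(U_t)+D-(n-s)\Phi$ at $r=r(t)$, while Lemma \ref{known}(a) gives $r\Phi'=2D$. Hence $\Theta$ is monotone, it has a finite limit $\Theta_\infty$, and
\begin{equation}\label{ident}
|\Theta'(t)|=2D(t),\qquad (n-s)\Theta(t)=\cE(U_t)-D(t)\quad\text{for a.e. }t>0 .
\end{equation}
To account for the interaction between scales, we spread the dissipation in time:
\[
\delta(t)^2:=e^{-st}+\int_0^\infty e^{-s|t-\tau|}D(\tau)\,d\tau,\qquad \Xi(t):=\int_t^\infty\delta(\tau)^2\,d\tau .
\]
Since $D\in L^1(0,\infty)$, both functions are positive, continuous and bounded, and they tend to zero. By Fubini's theorem and \eqref{ident},
\begin{equation}\label{tail}
\Xi(t)\le\frac1s\,\delta(t)^2+\frac2s\int_t^\infty D(\tau)\,d\tau=\frac1s\Big(\delta(t)^2+|\Theta(t)-\Theta_\infty|\Big).
\end{equation}

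\section{Dissipative estimates and regularity}\label{diss}

In this section we estimate the speed of the link in terms of $\delta$. We begin with a weak norm, for which no regularity of $\partial E$ is needed.

\begin{lemma}\label{weak}
Let $t\ge3$, and let $Z\in C^2(\R\times S)$ satisfy $|\nabla^iZ(\tau,\omega)|\le e^{-s|\tau-t|}$ for $i=0,1,2$. Then
\[
\Big|\int_\R\int_Sf\,\partial_\tau Z\,d\omega\,d\tau\Big|\le C\delta(t).
\]
\end{lemma}

\begin{proof}
\emph{Step 1} (A single scale). Let $j\ge3$ be an integer and let $d_j^2=\int_{j-2}^{j+2}D$. We claim that, for any $Z\in C^2$ supported in $\{|\tau-j|<1\}$,
\begin{equation}\label{one}
\Big|\iint f\,\partial_\tau Z\Big|\le C\|Z\|_{C^2}\,d_j .
\end{equation}
Write $x=r(\tau)\omega/r(j)$ and $\zeta(x)=|x|^{-n}Z(\tau,\omega)$. The left-hand side of \eqref{one} equals $|\int u_j\dv(x\zeta)\,dx|$.

The function $V=X\cdot\nabla U_j$ also solves $\dv(y^{1-s}\nabla V)=0$. Therefore $a(y)=\int V\zeta\,dx$ and $b(y)=\int V\Delta\zeta\,dx$ satisfy
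\[
(y^{1-s}a')'=-y^{1-s}b .
\]
The set $\operatorname{supp}\zeta\times(0,1)$ lies in $\{e^{-1}<|X|<e^2\}$. Hence the norms of $a$ and $b$ in $L^2((0,1),y^{1-s}dy)$ are at most $C\|Z\|_{C^2}d_j$. Integrating the equation twice, we find
\[
a(y)=a(0+)+c\,y^s+O(\|Z\|_{C^2}d_j)\quad\text{uniformly on }(0,1),
\]
for some constant $c$. The functions $1$ and $y^s$ are linearly independent, so $|a(0+)|\le C\|Z\|_{C^2}d_j$.

It remains to identify $a(0+)$. With $M(y)=\int U_j\zeta\,dx$ we have
\[
a(y)=-\int U_j\dv(x\zeta)\,dx+yM'(y).
\]
Since $|U_j|\le1$, the equation for $U_j$ gives $(y^{1-s}M')'=O(y^{1-s})$, so that $yM'=O(y^s)$. Thus $a(0+)=-\int u_j\dv(x\zeta)\,dx$, and \eqref{one} follows.

\emph{Step 2} (Summation). A partition of unity in $\tau$ gives $Z=\sum_{j\in\mathbb Z}Z_j$, with $Z_j$ supported in $\{|\tau-j|<1\}$ and $\|Z_j\|_{C^2}\le Ce^{-s|j-t|}$. We use \eqref{one} for $j\ge3$ and $|f|\le1$ for $j<3$. The integral is then at most
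\[
Ce^{-st}+C\sum_{j\ge3}e^{-s|j-t|}d_j\le C\delta(t),
\]
by the Cauchy--Schwarz inequality.
\end{proof}

From now on $\cC$ is a regular tangent cone of $E$. Let $\Sigma=\partial\cC\cap S$, a compact manifold of dimension $m:=n-2$, and let $\nu$ be the outer unit normal of $\cC$ along $\Sigma$. For a small function $\varphi$ on $\Sigma$ we put
\[
\Gamma_\varphi(p)=\cos\varphi(p)\,p+\sin\varphi(p)\,\nu(p),\qquad\Sigma_\varphi=\Gamma_\varphi(\Sigma).
\]
Let $A_\varphi\subset S$ be the region bounded by $\Sigma_\varphi$ which is close to $\cC\cap S$, and let $\cC_\varphi$ be the cone over $A_\varphi$. In the coordinates $(p,h)\mapsto\cos h\,p+\sin h\,\nu(p)$, the measure on $S$ is $J(p,h)\,dp\,dh$, where
\[
J(p,h)=\det\big(\cos h\,I+\sin h\,d\nu(p)\big).
\]
The distance from $E_t$ to $\cC$ is measured by the Lipschitz function
\[
\ell(t)=\int_t^{t+1}\|f(\tau,\cdot)-(2\chi_{A_0}-1)\|_{L^1(S)}\,d\tau .
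\]

\begin{lemma}\label{graph}
We have $H_\cC=0$ on $\Sigma$. Moreover, for every sufficiently small $\eta>0$ there are $T\ge3$ and $\ell_0>0$ with the following property. For each $t$ in the open set
\[
\cG=\{t>T:\ \ell(t)<\ell_0\}
\]
there is a smooth function $\varphi$ on $[t-2,t+2]\times\Sigma$ such that
\[
f(\tau,\cdot)=2\chi_{A_{\varphi(\tau)}}-1\ \text{ for }|\tau-t|\le2,\qquad\|\varphi\|_{C^3}\le\eta,\qquad\|\varphi\|_{C^k}\le C_k\ \text{ for all }k.
\]
The constants $C_k$ do not depend on $t$. If $t_j\to\infty$ and $\ell(t_j)\to0$, then $\varphi(t_j)\to0$ in $C^\infty(\Sigma)$.
\end{lemma}

\begin{proof}
Let $t_j\to\infty$ and $\ell(t_j)\to0$. Any subsequential limit of $E_{t_j}$ is a cone which agrees with $\cC$ on an annulus. Hence $E_{t_j}\to\cC$.

Cover $\partial\cC\cap\{e^{-3}\le|x|\le e^3\}$ by finitely many balls $B_{\rho/4}(x_i)$, $x_i\in\partial\cC$, with $\rho$ so small that $\cC$ is $\varepsilon_0\rho/2$-flat in each $B_\rho(x_i)$. By Lemma \ref{known}(b), the rescaled hypothesis of Lemma \ref{known}(c) holds for $E_{t_j}$ in these balls when $j$ is large, and the rest of the annulus contains no point of $\partial E_{t_j}$. So $\partial E_{t_j}$ is given there by graphs with uniform bounds in every $C^k$. These graphs converge uniformly, hence smoothly, to $\partial\cC$.

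The assertions on $\varphi$ therefore hold for $t=t_j$ and $j$ large. As the sequence was arbitrary, $T$ and $\ell_0$ exist. Finally, such a sequence does exist because $\cC$ is a tangent cone, and passing to the limit in $H_{E_{t_j}}=0$ gives $H_\cC=0$ on $\Sigma$.
\end{proof}

The functions $\varphi$ belonging to different times $t$ agree on their common domain. For $t\in\cG$ we define
\[
\kappa(t)=\|\partial_\tau\varphi\|_{C^2([t-1,t+1]\times\Sigma)},\qquad w_t=2\big(\chi_{E_t}-\chi_{\cC_{\varphi(t)}}\big).
\]
Thus $w_t$ compares $E_t$ with the cone which has the same section by the unit sphere. Note that
\begin{equation}\label{L1}
\|f(\tau,\cdot)-f(t,\cdot)\|_{L^1(S)}\le C\kappa(t)\quad\text{for }|\tau-t|\le1 .
\end{equation}

\begin{proposition}\label{speed}
Let $\epsilon\in(0,1)$ and $t\in\cG$.

(a) $\kappa(t)\le C\delta(t)^{1-\epsilon}$.

(b) If $K\in C^2(\R^n\setminus\{0\})$ satisfies $|z|^i|\nabla^iK(z)|\le\min\{1,|z|^{-n-s}\}$ for $i=0,1,2$, then
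\[
\Big|\int_{\R^n}Kw_t\,dz\Big|\le C\delta(t)^{1-\epsilon}.
\]
\end{proposition}

\begin{proof}
(a) Let $g=J(p,\varphi)\partial_\tau\varphi$ and $\zeta\in C_c^2((t-2,t+2)\times\Sigma)$. Extend $\zeta$ to be constant along the geodesics normal to $\Sigma$, and multiply it by a fixed cutoff which equals $1$ within distance $\eta$ of $\Sigma$. The resulting function $Z$ satisfies $\iint f\partial_\tau Z=-2\iint g\zeta\,dp\,d\tau$. By Lemma \ref{weak},
\[
\Big|\iint g\zeta\Big|\le C\delta(t)\|\zeta\|_{C^2}.
\]
Fix $N$ with $H^N\subset C^2$ on $\R\times\Sigma$. Let $\chi(\tau)$ be a cutoff supported in $(t-2,t+2)$ and equal to $1$ on $[t-1,t+1]$. Then $\|\chi g\|_{H^{-N}}\le C\delta(t)$, while $\|\chi g\|_{H^k}\le C_k$ for all $k$ by Lemma \ref{graph}. Interpolation with $k$ large gives $\|\chi g\|_{H^N}\le C\delta(t)^{1-\epsilon}$. Dividing by $J$, we obtain (a).

(b) Write $z=r(\tau)\omega/r(t)$ and $\zeta(\tau,\omega)=|z|^nK(z)$. Then $\zeta$ and its derivatives up to order two are bounded by $Ce^{-s|\tau-t|}$. Let $\bar\zeta(\omega)=\int_\R\zeta\,d\tau$, fix $\chi_0\in C_c^\infty(-1,1)$ with integral one, and put
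\[
Z(\tau,\omega)=\int_{-\infty}^\tau\big(\zeta(\sigma,\omega)-\chi_0(\sigma-t)\bar\zeta(\omega)\big)\,d\sigma .
\]
The integrand has total integral zero, so a constant multiple of $Z$ satisfies the hypothesis of Lemma \ref{weak}. Now
\begin{align*}
\int Kw_t\,dz&=\iint\zeta(\tau,\omega)\big(f(\tau,\omega)-f(t,\omega)\big)\\
&=\iint f\,\partial_\tau Z+\iint\chi_0(\tau-t)\bar\zeta(\omega)\big(f(\tau,\omega)-f(t,\omega)\big).
\end{align*}
By Lemma \ref{weak} and \eqref{L1}, this is bounded by $C(\delta(t)+\kappa(t))$, and we conclude by (a).
\end{proof}

\section{The energy of the link}\label{link}

On cones, the fractional perimeter reduces to an interaction energy on $S$. Define
\[
\mathsf K(\omega,\omega')=\int_0^\infty\frac{\lambda^{n-1}\,d\lambda}{|\omega-\lambda\omega'|^{n+s}},\qquad
\cP(\varphi)=\int_{A_\varphi}\int_{S\setminus A_\varphi}\mathsf K(\omega,\omega')\,d\omega'\,d\omega .
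\]
The kernel $\mathsf K$ depends only on $\omega\cdot\omega'$ and is comparable to $|\omega-\omega'|^{-(n-1)-s}$. We fix $\beta\in(s,1)$ and set
\[
\cX=C^{1,\beta}(\Sigma),\qquad\cY=C^{\beta-s}(\Sigma),\qquad
\cM(\varphi)(p)=J(p,\varphi(p))\,H_{\cC_\varphi}(\Gamma_\varphi(p)).
\]
Boundary integral formulas for $H$ were used in \cite{CFW} to prove its differentiability between such H\"older spaces. We need analyticity, which we obtain by complexification.

\begin{proposition}\label{analytic}
There is a ball $\mathcal U\subset\cX$ centered at $0$ on which the following hold.

(a) $\cM:\mathcal U\to\cY$ is real analytic. For smooth $\varphi$, the norm $\|\cM(\varphi)\|_{C^k}$ is bounded in terms of $\|\varphi\|_{C^{k+2}}$.

(b) $\cP$ is differentiable, and $\cP'(\varphi)\psi=\int_\Sigma\cM(\varphi)\psi\,dp$.

(c) $\cM(0)=0$, and $\cM'(0):\cX\to\cY$ is a Fredholm operator of index zero.
\end{proposition}

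\begin{proof}
\emph{Step 1} (An integral over $\Sigma$). Since $\dv(z|z|^{-n-s})=-s|z|^{-n-s}$ and $\beta>s$, the divergence theorem gives, for $x\in\Sigma_\varphi$,
\[
H_{\cC_\varphi}(x)=\frac2s\int_{\partial\cC_\varphi}\frac{(z-x)\cdot\nu_{\cC_\varphi}(z)}{|z-x|^{n+s}}\,d\mathcal H^{n-1}(z).
\]
The normal of a cone is orthogonal to its rays, and $|\lambda x'-x|^2=(1-\lambda)^2+\lambda|x'-x|^2$ for unit vectors $x,x'$. Integrating along the rays, we get
\begin{equation}\label{rep}
H_{\cC_\varphi}(\Gamma_\varphi(p))=\frac2s\int_\Sigma N_\varphi(p,q)\,G(Q_\varphi(p,q))\,dq,
\end{equation}
where
\begin{gather*}
G(\xi)=\int_0^\infty\frac{\lambda^{n-2}\,d\lambda}{((1-\lambda)^2+\lambda\xi)^{(n+s)/2}},\qquad
N_\varphi(p,q)=(\Gamma_\varphi(q)-\Gamma_\varphi(p))\cdot\mathbf n_\varphi(q),\\
Q_\varphi(p,q)=(\Gamma_\varphi(q)-\Gamma_\varphi(p))\cdot(\Gamma_\varphi(q)-\Gamma_\varphi(p)).
\end{gather*}
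Here $\mathbf n_\varphi$ is the outer unit normal multiplied by the Jacobian of $\Gamma_\varphi$. In other words, it is the cross product of $\Gamma_\varphi,\partial_1\Gamma_\varphi,\dots,\partial_m\Gamma_\varphi$, computed in a suitably oriented orthonormal frame of $\Sigma$.

The function $G$ is holomorphic in the sector $|\arg\xi|<\pi/3$. For $|\xi|\le10$ in this sector we claim that
\begin{equation}\label{G}
G(\xi)=c_0\,\xi^{-(m+1+s)/2}+R(\xi),\qquad|R(\xi)|\le C|\xi|^{-(m+s)/2},
\end{equation}
with $c_0=\int_\R(1+\sigma^2)^{-(n+s)/2}d\sigma$. Indeed, the first term is the integral over $\lambda\in\R$ of $((1-\lambda)^2+\xi)^{-(n+s)/2}$. The range $|\lambda-1|>1/2$ contributes $O(1)$ to both integrals. For $|\lambda-1|\le1/2$, the two integrands differ by at most $C|\lambda-1|((1-\lambda)^2+|\xi|)^{-(n+s)/2}$, which proves \eqref{G}. By Cauchy's estimates, each derivative of $G$ or $R$ costs one factor $|\xi|^{-1}$ in the region $|\arg\xi|\le\pi/6$, $|\xi|\le5$.

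\emph{Step 2} (Analyticity). Let $\varphi$ be complex valued and small in $C^{1,\beta}$, and extend the dot and cross products multilinearly. Then
\[
Q_\varphi(p,q)=|p-q|^2\big(1+O(\|\varphi\|_{C^1})\big),
\]
so the integrand of \eqref{rep} is defined for $p\ne q$ and is holomorphic in $\varphi$. Away from the diagonal it is uniformly Lipschitz in $p$. Near the diagonal we localize by a partition of unity and write $q=p+v$ in a chart. Since $\mathbf n_\varphi\cdot\partial_i\Gamma_\varphi=0$,
\[
N_\varphi(p,p+v)=\int_0^1\big[\big(D\Gamma_\varphi(p+\sigma v)-D\Gamma_\varphi(p+v)\big)v\big]\cdot\mathbf n_\varphi(p+v)\,d\sigma .
\]
Hence $|N_\varphi|\le C|v|^{1+\beta}$. If $p$ is replaced by $p+h$ with $v$ fixed, then $N_\varphi$ changes by at most $C|v||h|^\beta$ and $Q_\varphi$ by at most $C|v|^2|h|^\beta$. By \eqref{G}, the localized integrand $I(p,v)$ satisfies
\[
|I(p,v)|\le C|v|^{\beta-s-m},\qquad|I(p+h,v)-I(p,v)|\le C|h|^\beta|v|^{-s-m}.
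\]
We use the first bound for $|v|\le|h|$ and the second for $|v|>|h|$. This shows that \eqref{rep} is bounded in $C^{\beta-s}$, uniformly on a complex ball of $C^{1,\beta}$. It is holomorphic in $\varphi$ for each fixed $p$. By Cauchy's formula it is therefore holomorphic with values in $C^{\beta-s}$. The factor $J(\cdot,\varphi)$ is entire in $\varphi$, so $\cM$ is analytic.

For smooth $\varphi$, the derivatives of $N_\varphi(p,p+v)$ and $Q_\varphi(p,p+v)$ in $p$ up to order $k$ are $O(|v|^2)$, with constants controlled by $\|\varphi\|_{C^{k+2}}$. Those of $I$ are then $O(|v|^{1-s-m})$, which is integrable. This completes the proof of (a).

\emph{Step 3} (First variation). Multiply $\mathsf K$ by a smooth function of $|\omega-\omega'|/\sigma$ which vanishes near $0$ and equals $1$ on $[1,\infty)$. For the resulting bounded kernel $\mathsf K_\sigma$, the derivative of the energy in the direction $\psi$ is
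\[
\int_\Sigma\psi(p)\,J(p,\varphi(p))\int_S(\chi_{S\setminus A_\varphi}-\chi_{A_\varphi})(\omega')\,\mathsf K_\sigma(\Gamma_\varphi(p),\omega')\,d\omega'\,dp .
\]
For the hemisphere tangent to $A_\varphi$ at $\Gamma_\varphi(p)$, the inner integral vanishes by symmetry. After subtracting it, the integral converges absolutely for $\sigma=0$, because $\beta>s$. In polar coordinates its limit is $H_{\cC_\varphi}(\Gamma_\varphi(p))$, and the convergence is uniform in $p$ and $\varphi$. Integrating along a segment and letting $\sigma\to0$, we obtain
\[
\cP(\varphi+\psi)-\cP(\varphi)=\int_0^1\int_\Sigma\cM(\varphi+\lambda\psi)\psi\,dp\,d\lambda,
\]
which proves (b).

\emph{Step 4} (Linearization). By Lemma \ref{graph}, $\cM(0)=0$. Thus $\cM'(0)\psi$ is the derivative of \eqref{rep} at $\varphi=0$ in the direction $\psi$. Denoting such derivatives by a dot, we have $\dot\Gamma=\psi\nu$ and $\dot{\mathbf n}(q)=-\nabla\psi(q)+\psi(q)(\mathsf h(q)\nu(q)-q)$, where $\mathsf h=\operatorname{tr}d\nu$. Therefore
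\begin{align*}
\dot N&=\big[\psi(q)-\psi(p)-(q-p)\cdot\nabla\psi(q)\big]\\
&\qquad+\psi(p)\big(1-\nu(p)\cdot\nu(q)\big)+\psi(q)\,(q-p)\cdot\big(\mathsf h(q)\nu(q)-q\big),\\
\dot Q&=2(q-p)\cdot\big(\psi(q)\nu(q)-\psi(p)\nu(p)\big).
\end{align*}
Outside the square bracket, the coefficients of $\psi(p)$ and $\psi(q)$ are smooth and $O(|p-q|^2)$. The same is true of $N_0$. So these terms contribute to $\dot NG+N_0G'\dot Q$ kernels which, together with their $p$-derivatives at fixed $v$, are $O(|v|^{1-s-m})$. The corresponding operators are bounded on $C^1(\Sigma)$, hence compact from $\cX$ to $\cY$.

The square bracket is bounded by $C|v|\|\psi\|_{C^1}$. When $p$ is shifted by $h$ at fixed $v$, it changes by at most $C|v||h|^{\beta-s}\|\psi\|_{C^{1,\beta-s}}$. Its integral against $R(|p-q|^2)=O(|v|^{-m-s})$ thus defines a bounded operator from $C^{1,\beta-s}$ to $\cY$, which is compact on $\cX$. We conclude that $\cM'(0)$ is a compact perturbation of $(2c_0/s)L$, where
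\[
L\psi(p)=\int_\Sigma\frac{\psi(q)-\psi(p)-(q-p)\cdot\nabla\psi(q)}{|p-q|^{m+1+s}}\,dq .
\]

In a chart, the kernels in $L$ have asymptotic expansions in functions which are smooth in $p$ and homogeneous in $v$ of non-integer degree. Hence $L$ is a classical pseudodifferential operator of order $1+s$ (see \cite[Chapter 7]{T}). To compute its principal symbol, write $\int_{\R^m}(1-\cos\xi\cdot v)|v|^{-m-1-s}dv=c_1|\xi|^{1+s}$, with $c_1>0$. Then
\[
\int_{\R^m}\frac{\cos(\xi\cdot v)-1+(\xi\cdot v)\sin(\xi\cdot v)}{|v|^{m+1+s}}\,dv=\big(-1+(1+s)\big)c_1|\xi|^{1+s}=sc_1|\xi|^{1+s}.
\]
So $L$ differs from $sc_1(1-\Delta_\Sigma)^{(1+s)/2}$ by an operator of order $s$. By the mapping properties on H\"older spaces \cite[Chapter 13]{T}, the operator $(1-\Delta_\Sigma)^{(1+s)/2}$ is an isomorphism from $\cX$ onto $\cY$, and an operator of order $s$ is compact between these spaces. This proves (c).
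\end{proof}

We take $\eta$ in Lemma \ref{graph} so small that $\varphi(t)\in\mathcal U$ for $t\in\cG$. The next result says that $\varphi(t)$ is almost a critical point of $\cP$, and that $\cP(\varphi(t))$ reproduces the monotone quantity to almost second order.

\begin{proposition}\label{compare}
There is $c_*=c_*(n,s)>0$ such that, for all $\epsilon\in(0,1)$ and $t\in\cG$,
\begin{align}
\|\cM(\varphi(t))\|_\cY&\le C\delta(t)^{1-\epsilon},\label{grad}\\
|(n-s)\Theta(t)-c_*\cP(\varphi(t))|&\le C\delta(t)^{2-2\epsilon}.\label{energy}
\end{align}
\end{proposition}

\begin{proof}
We write $w$, $\kappa$, $\delta$ for $w_t$, $\kappa(t)$, $\delta(t)$. Let $\chi$ be a radial cutoff which equals $1$ for $|\log|z||\le1/2$ and is supported in $\{|\log|z||<1\}$. We split $w=\chi w+(1-\chi)w$. By the definition of $\kappa$, the function $\chi w$ vanishes outside the thin wedge
\[
\Lambda=\{\lambda\omega:\ e^{-1}<\lambda<e,\ \omega\in S,\ \dist(\omega,\Sigma_{\varphi(t)})\le C\kappa|\lambda-1|\}.
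\]

\emph{Step 1} (The gradient). Let $x\in\Sigma_{\varphi(t)}$. Since $H_{E_t}(x)=0$,
\[
H_{\cC_{\varphi(t)}}(x)=\mathrm{p.v.}\int\frac{w(z)}{|x-z|^{n+s}}\,dz .
\]
Up to a constant factor, the kernel $(1-\chi(z))|x-z|^{-n-s}$ is admissible in Proposition \ref{speed}(b). So $(1-\chi)w$ contributes at most $C\delta^{1-\epsilon}$. Outside a cylinder of fixed small size around $x$, the contribution of $\chi w$ is at most $C|\Lambda|\le C\kappa$.

Inside the cylinder we use Cartesian coordinates $(z',z_n)$ centered at $x$, with the $z_n$-axis normal to $\partial\cC_{\varphi(t)}$. Since $\eta$ is small, $E_t$ and $\cC_{\varphi(t)}$ are the subgraphs of functions $g_1,g_2$ with
\[
g_i(0)=0,\qquad\|g_i\|_{C^2}\le C,\qquad\|g_1-g_2\|_{C^2}\le C\kappa .
\]
Let $F(\sigma)=\int_0^\sigma(1+\xi^2)^{-(n+s)/2}d\xi$. We integrate in $z_n$ and pair $z'$ with $-z'$. The contribution of the cylinder becomes
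\[
\int\frac{\Psi(b_1,a_1)-\Psi(b_2,a_2)}{|z'|^{n-1+s}}\,dz',\qquad\Psi(b,a)=F(a+b)-F(a-b),
\]
where
\[
b_i=\frac{g_i(z')+g_i(-z')}{2|z'|},\qquad a_i=\frac{g_i(z')-g_i(-z')}{2|z'|}.
\]
We have $|\partial_b\Psi|\le2$ and $|\partial_a\Psi|\le C|b|$. Also $|b_i|\le C|z'|$, $|b_1-b_2|\le C\kappa|z'|$ and $|a_1-a_2|\le C\kappa$. The numerator is thus at most $C\kappa|z'|$, and the integral is at most $C\kappa$.

By Proposition \ref{speed}(a), we have shown that $\|\cM(\varphi(t))\|_{L^\infty}\le C\delta^{1-\epsilon}$ for every $\epsilon$. The $C^k$ norms of $\cM(\varphi(t))$ are bounded, by Lemma \ref{graph} and Proposition \ref{analytic}(a). Since $\epsilon$ is arbitrary, interpolation gives \eqref{grad}.

\emph{Step 2} (The extension of a cone). For a bounded function $g$ on $S$, let $V_g$ be the extension of $x\mapsto g(x/|x|)$. It is homogeneous of degree zero, so $\dv_{S_+}(y^{1-s}\nabla_{S_+}V_g)=0$. Suppose that $g$ is smooth. We integrate by parts on $S_+$ and use the formula of \cite{CS} for the weighted normal derivative. By the symmetry of $\mathsf K$,
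\begin{align*}
\cE(V_g)&=c\int_Sg(\omega)\int_{\R^n}\frac{g(\omega)-g(z/|z|)}{|\omega-z|^{n+s}}\,dz\,d\omega\\
&=\frac c2\int_S\int_S\mathsf K(\omega,\omega')\big(g(\omega)-g(\omega')\big)^2\,d\omega'\,d\omega,
\end{align*}
with $c=c(n,s)>0$. By density this identity extends to bounded $g\in H^{s/2}(S)$. We apply it to $g=f(t,\cdot)$. Writing $V=V_g$, we find
\begin{equation}\label{cone}
\cE(V)=c_*\cP(\varphi(t)),\qquad c_*=4c .
\end{equation}

\emph{Step 3} (The error). Let $W=U_t-V$, which is the extension of $w$. For $X\in S_+$, let $\varrho(X)$ be the distance from $X$ to $\Sigma_{\varphi(t)}\times\{0\}$. We claim that
\begin{equation}\label{W}
|W(X)|+y|\nabla W(X)|\le C\delta^{1-\epsilon}\,y^s\varrho(X)^{-s},\qquad X\in S_+ .
\end{equation}
Consider the kernels
\[
z\mapsto y^{-s}(1-\chi(z))P(x-z,y),\qquad z\mapsto y^{1-s}(1-\chi(z))\nabla P(x-z,y).
\]
They are admissible in Proposition \ref{speed}(b), up to a factor independent of $X\in S_+$. Since $\varrho\le2$, this proves \eqref{W} for the extension of $(1-\chi)w$.

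For $\chi w$ we use $P+y|\nabla P|\le Cy^s|X|^{-n-s}$. If $z=\lambda\omega\in\Lambda$, then $|X-(z,0)|\ge|\lambda-1|$ and $\dist(z,\Sigma_{\varphi(t)})\le C|\lambda-1|$. It follows that $\varrho(X)\le C|X-(z,0)|$. It also follows that the part of $\Lambda$ within distance $\rho$ of $X$ lies in a $C\kappa\rho$-neighborhood of $\partial\cC_{\varphi(t)}$, and so has measure at most $C\kappa\rho^n$. Summing over dyadic $\rho\ge\varrho(X)/C$ gives
\[
\int_\Lambda|X-(z,0)|^{-n-s}\,dz\le C\kappa\,\varrho(X)^{-s},
\]
and \eqref{W} follows from Proposition \ref{speed}(a).

The set $\Sigma_{\varphi(t)}\times\{0\}$ has codimension two in $\overline{S_+}$. In its normal planes, $y^{s-1}\varrho^{-2s}$ is comparable to a function which is homogeneous of degree $-1-s>-2$ and integrable in the angle. Hence
\begin{equation}\label{W2}
\int_{S_+}y^{1-s}|\nabla W|^2\le C\delta^{2-2\epsilon}\int_{S_+}y^{s-1}\varrho^{-2s}\le C\delta^{2-2\epsilon}.
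\end{equation}
By \eqref{W} and \eqref{W2}, $W$ belongs to $H^1(S_+,y^{1-s})$ and has zero trace on the equator. It is therefore an admissible test function in the equation for $V$, which yields $\cE(U_t)=\cE(V)+\cE(W)$. Moreover, $X\cdot\nabla U_t=X\cdot\nabla W$, so \eqref{W2} bounds both $\cE(W)$ and $D(t)$. Now \eqref{ident} and \eqref{cone} give \eqref{energy} for a.e.\ $t\in\cG$, and by continuity for all $t\in\cG$.
\end{proof}

\section{Convergence to a single cone}\label{conv}

We can now state the main result.

\begin{theorem}\label{main}
Let $n\ge3$ and $s\in(0,1)$, and let $E$ satisfy (H1)--(H3), in case (i) or in case (ii). Assume that one tangent cone $\cC$ of $E$ is regular. Then $\cC$ is the only tangent cone. More precisely, there are $t_0>0$ and a smooth function $\varphi$ on $[t_0,\infty)\times\Sigma$ such that $E$ coincides, in the region $\{|x|=r(t):t\ge t_0\}$, with
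\[
\{r(t)\omega:\ t\ge t_0,\ \omega\in A_{\varphi(t)}\},
\]
and
\begin{equation}\label{limit}
\lim_{t\to\infty}\|\varphi(t)\|_{C^k(\Sigma)}=0\quad\text{for every }k .
\end{equation}
Furthermore, there is $\gamma=\gamma(\cC,s)>0$ such that
\begin{equation}\label{rate}
\|\varphi(t)\|_{C^k(\Sigma)}\le C_k\,t^{-\gamma}\quad\text{for all }t\ge t_0\text{ and all }k .
\end{equation}
\end{theorem}

The proof uses the following gradient inequality for the energy of the link.

\begin{lemma}\label{LS}
There are $\theta\in(0,\frac12]$ and $\sigma,C>0$, depending only on $\cC$ and $s$, such that
\[
|\cP(\varphi)-\cP(0)|^{1-\theta}\le C\|\cM(\varphi)\|_\cY\quad\text{whenever }\|\varphi\|_\cX<\sigma .
\]
\end{lemma}

\begin{proof}
By Feehan and Maridakis \cite[Theorem 2]{FM}, this inequality holds under the following hypotheses:
\begin{itemize}
\item $\cX\subset\cY\subset\cX^*$ are continuously embedded Banach spaces, and $\langle\psi,\psi\rangle\ne0$ for $0\neq\psi\in\cX$;
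\item $\cP$ is of class $C^2$ near $0$, and its gradient $\cM$ is real analytic with values in $\cY$;
\item $\cM(0)=0$, and $\cM'(0):\cX\to\cY$ is Fredholm of index zero.
\end{itemize}
The first holds with the $L^2(\Sigma)$ pairing. The other two are Proposition \ref{analytic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We decrease $\eta$ in Lemma \ref{graph} so that $\|\varphi(t)\|_\cX<\sigma$ on $\cG$. Choose $t_j\to\infty$ with $E_{t_j}\to\cC$. Then $\ell(t_j)\to0$, so $t_j\in\cG$ for large $j$ and $\varphi(t_j)\to0$ in $C^\infty$. Passing to the limit in \eqref{energy} gives $(n-s)\Theta_\infty=c_*\cP(0)$.

Fix $\mu$ with $0<\mu<\theta/(1-\theta)$, so that $\mu<1$. Let $\epsilon\in(0,\mu)$ be so small that $(1-\epsilon)/(1-\theta)\ge1+\mu$. Since $\theta\le1/2$, we also have $2-2\epsilon\ge1+\mu$. For $t\in\cG$, Proposition \ref{compare} and Lemma \ref{LS} give
\[
|\Theta(t)-\Theta_\infty|\le C\delta(t)^{2-2\epsilon}+C\delta(t)^{\frac{1-\epsilon}{1-\theta}}\le C\delta(t)^{1+\mu}.
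\]
Together with \eqref{tail}, this yields
\begin{equation}\label{loj}
\Xi(t)\le C\delta(t)^{1+\mu},\qquad t\in\cG .
\end{equation}
Put $b=(\mu-\epsilon)/(1+\mu)>0$. Using $\Xi'=-\delta^2$, then \eqref{loj}, and then Proposition \ref{speed}(a), we obtain on $\cG$
\begin{equation}\label{length}
-\frac{d}{dt}\,\Xi^b=b\,\Xi^{-\frac{1+\epsilon}{1+\mu}}\,\delta^2\ge\frac1C\,\delta^{1-\epsilon}\ge\frac1C\,\kappa .
\end{equation}

We next show that $\cG$ contains a half-line. Let $[t_j,t^*)$ be the largest interval in $\cG$ with left endpoint $t_j$. By \eqref{L1}, $|\ell'(t)|\le C\kappa(t)$ a.e.\ on this interval. Hence \eqref{length} gives
\[
\ell(t)\le\ell(t_j)+C\,\Xi(t_j)^b,\qquad t_j\le t<t^*,
\]
with $C$ independent of $j$. For $j$ large the right-hand side is less than $\ell_0/2$. If $t^*$ were finite, continuity of $\ell$ would then place $t^*$ in the open set $\cG$, which contradicts maximality. Thus $t^*=\infty$, and we take $t_0=t_j$.

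For $t\ge t_0$ we integrate $\partial_\tau\varphi$ from $t$ to $t_i$ and let $i\to\infty$. By \eqref{length},
\begin{equation}\label{final}
\|\varphi(t)\|_{C^2(\Sigma)}\le\int_t^\infty\kappa(\tau)\,d\tau\le C\,\Xi(t)^b .
\end{equation}
The right-hand side tends to zero, and interpolation with the bounds of Lemma \ref{graph} gives \eqref{limit}. In particular, $E_t\to\cC$ in $L^1_{\rm loc}$ as $t\to\infty$.
\end{proof}

\begin{proof}[Proof of \eqref{rate}]
By \eqref{loj}, $\Xi'\le-C^{-1}\Xi^{2/(1+\mu)}$ on $[t_0,\infty)$. Integration gives $\Xi(t)\le Ct^{-(1+\mu)/(1-\mu)}$, and \eqref{final} becomes
\[
\|\varphi(t)\|_{C^2(\Sigma)}\le Ct^{-\frac{\mu-\epsilon}{1-\mu}} .
\]
Interpolation extends this to every $C^k$, with an arbitrarily small loss in the exponent. We may take $\mu$ close to $\theta/(1-\theta)$ and $\epsilon$ close to $0$. Hence \eqref{rate} holds for every $\gamma<\theta/(1-2\theta)$, and for every $\gamma$ if $\theta=1/2$.
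\end{proof}

In low dimensions the assumption on the cone is automatic for minimizers. Let $n_*(s)\le\infty$ be the least dimension in which there is a minimizing cone with nonempty boundary other than a half-space.

\begin{corollary}\label{cor}
Let $3\le n\le n_*(s)$. This holds for $n=3$ and every $s\in(0,1)$, and for $3\le n\le8$ if $s$ is close to $1$.

(a) Every local minimizer has a unique tangent cone at each boundary point in $\Omega$. Every minimizer in $\R^n$ with nonempty boundary has a unique tangent cone at infinity. In both cases \eqref{rate} holds.

(b) The densities $\Phi$ of the minimizing cones in $\R^n$ form a finite set.
\end{corollary}

\begin{proof}
The bounds on $n_*(s)$ are the results of \cite{SV} and \cite{CV}. By compactness and the density estimates \cite[Sections 3 and 4]{CRS}, the cones in (a) are minimizing and have nonempty boundary. By dimension reduction \cite[Section 10]{CRS}, all such cones are regular when $n\le n_*(s)$. So (a) follows from Theorem \ref{main}.

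For (b), suppose that $\cC^j$ are minimizing cones with nonempty boundary and pairwise distinct densities. A subsequence converges to a minimizing cone $\cC$, which is regular. As in Lemma \ref{graph}, the links converge smoothly, so $\cC^j=\cC_{\varphi_j}$ with $\varphi_j\to0$ in $\cX$ and $\cM(\varphi_j)=0$. By Lemma \ref{LS}, $\cP(\varphi_j)=\cP(0)$ for large $j$. But by \eqref{ident} and \eqref{cone}, the density of $\cC^j$ equals $c_*\cP(\varphi_j)/(n-s)$. This is a contradiction.
\end{proof}

\begin{remark}
The Lawson-type cones of \cite{DPW} are regular. Theorem \ref{main} therefore applies to every set satisfying (H1)--(H3) which has one of them as a tangent cone, whether or not the set is minimizing. In case (i) the theorem also shows that the origin is an isolated singular point. For integrable cones one expects a rate which is a power of $r$, as in \cite{AA}. Because of the loss $\epsilon$ in Proposition \ref{speed}, our argument does not give this.
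\end{remark}

\begin{thebibliography}{99}

\bibitem{AA} W.~K. Allard and F.~J. Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981), 215--265.

\bibitem{BFV} B. Barrios, A. Figalli and E. Valdinoci, \emph{Bootstrap regularity for integro-differential operators and its application to nonlocal minimal surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 13 (2014), 609--639.

\bibitem{CFW} X. Cabr\'e, M.~M. Fall and T. Weth, \emph{Delaunay hypersurfaces with constant nonlocal mean curvature}, J. Math. Pures Appl. 110 (2018), 32--70.

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre and O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010), 1111--1144.

\bibitem{CS} L. Caffarelli and L. Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007), 1245--1260.

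\bibitem{CV} L. Caffarelli and E. Valdinoci, \emph{Regularity properties of nonlocal minimal surfaces via limiting arguments}, Adv. Math. 248 (2013), 843--871.

\bibitem{CM} T.~H. Colding and W.~P. Minicozzi II, \emph{Uniqueness of blowups and \L ojasiewicz inequalities}, Ann. of Math. 182 (2015), 221--285.

\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, \emph{Nonlocal $s$-minimal surfaces and Lawson cones}, J. Differential Geom. 109 (2018), 111--175.

\bibitem{ESV} M. Engelstein, L. Spolaor and B. Velichkov, \emph{Uniqueness of the blowup at isolated singularities for the Alt--Caffarelli functional}, Duke Math. J. 169 (2020), 1541--1601.

\bibitem{FM} P.~M.~N. Feehan and M. Maridakis, \emph{\L ojasiewicz--Simon gradient inequalities for analytic and Morse--Bott functions on Banach spaces}, J. Reine Angew. Math. 765 (2020), 35--67; arXiv:1510.03817.

\bibitem{GG} H. Gajewski and J.~A. Griepentrog, \emph{A descent method for the free energy of multicomponent systems}, Discrete Contin. Dyn. Syst. 15 (2006), 505--528.

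\bibitem{G} C.~G. Gal, \emph{Global attractor for a nonlocal model for biological aggregation}, arXiv preprint, 2013.

\bibitem{MSW} V. Millot, Y. Sire and K. Wang, \emph{Asymptotics for the fractional Allen--Cahn equation and stationary nonlocal minimal surfaces}, Arch. Ration. Mech. Anal. 231 (2019), 1129--1216.

\bibitem{M} J. Moy, \emph{$C^{1,\alpha}$ regularity of hypersurfaces of bounded nonlocal mean curvature in Riemannian manifolds}, arXiv preprint, 2023.

\bibitem{SV} O. Savin and E. Valdinoci, \emph{Regularity of nonlocal minimal cones in dimension 2}, Calc. Var. Partial Differential Equations 48 (2013), 33--39.

\bibitem{S1} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983), 525--571.

\bibitem{S2} L. Simon, \emph{Theorems on Regularity and Singularity of Energy Minimizing Maps}, Birkh\"auser, Basel, 1996.

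\bibitem{T} M.~E. Taylor, \emph{Partial Differential Equations}, vols. II and III, second edition, Springer, New York, 2011.

\end{thebibliography}
\end{document}
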